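\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\Per}{Per}
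\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Polynomial bounds for preperiodic points of maps with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a rational function of degree $d\geq2$ over a number field $K$, with good reduction outside a set of $s$ places that contains the archimedean ones. We show that $\phi$ agrees with a single map of degree at most one on all but $O(s^2)$ of its $K$-rational preperiodic points. Hence there are at most $d+O(s^2)$ such points, and either the periodic ones or the non-periodic ones number $O(s^2)$. Earlier bounds of these two kinds, linear in $d$ or independent of $d$, were exponential in $s$. We also bound the number of rational preperiodic points by $O(ds(1+\log s/\log d))$, which improves the dependence on $d$ in theorems of Benedetto and Yap. All implied constants are absolute and effective. Examples show that $s^2$ cannot be replaced by $o(s\log s)$ in the first statement.
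\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $\phi\in K(z)$ have degree $d\geq 2$, with iterates $\phi^n$. A point $x\in\PP^1(K)$ is \emph{periodic} if $\phi^n(x)=x$ for some $n\geq1$, and \emph{preperiodic} if its forward orbit is finite. The preperiodic points that are not periodic are the \emph{tail} points. We write $\Per(\phi,K)$, $\PrePer(\phi,K)$ and $\Tail(\phi,K)$ for these three subsets of $\PP^1(K)$. They are finite by Northcott's theorem \cite{No}, and the central question about their size is the following.

\begin{conjecture}[Morton and Silverman \cite{MS}, case of $\PP^1$]
The cardinality of $\PrePer(\phi,K)$ is bounded in terms of $d$ and $[K:\QQ]$.
\end{conjecture}

Uniform bounds are available for special families (see \cite{Zh} for unicritical polynomials). For general maps one allows the bound to depend on the size $s$ of a set $S$ of places outside which $\phi$ has good reduction. Troncoso \cite{Tr} found that the degree can then often be dispensed with: three rational tail points force $|\Per(\phi,K)|\leq 2^{16s}+3$, and four rational periodic points force $|\Tail(\phi,K)|\leq 4\cdot2^{16s}$. He deduced that $|\PrePer(\phi,K)|\leq 5\cdot 2^{16sd^3}+3$.

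This paper gives bounds that are polynomial in $s$. The main one describes the action of $\phi$ on its rational preperiodic points, up to an error that depends neither on $d$ nor on $K$. In the next four statements, $c$ is an effectively computable absolute constant.

\begin{theorem}\label{main}
Let $K$ be a number field, and let $S$ be a set of $s$ places of $K$ that includes the archimedean places. Let $\phi\in K(z)$ have degree $d\geq2$ and good reduction outside $S$. Then one can remove at most $cs^2$ points from $\PrePer(\phi,K)$ so that the remaining set $X_0$ has one of the following properties.
\begin{enumerate}
\item[(a)] $X_0$ consists of periodic points, and $\phi$ agrees on $X_0$ with an element of $\PGL_2(K)$.
\item[(b)] $X_0$ consists of tail points, and $\phi$ is constant on $X_0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Under the hypotheses of Theorem \ref{main},
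\begin{enumerate}
\item[(a)] $\min\{|\Per(\phi,K)|,|\Tail(\phi,K)|\}\leq cs^2$;
\item[(b)] $|\phi(\Tail(\phi,K))|\leq cs^2+1$;
\item[(c)] $|\PrePer(\phi,K)|\leq d+1+cs^2$.
\end{enumerate}
\end{corollary}

At the cost of a logarithm, linearly many points of one kind are enough to control the points of the other kind.

\begin{theorem}\label{threshold}
Assume the hypotheses of Theorem \ref{main}.
\begin{enumerate}
\item[(a)] If $|\Tail(\phi,K)|\geq cs$, then $|\Per(\phi,K)|\leq cs^2\log (2s)$.
\item[(b)] If $|\Per(\phi,K)|\geq cs$, then $|\Tail(\phi,K)|\leq cs^2\log (2s)$.
\end{enumerate}
\end{theorem}

When $d$ is small compared with $s$, a different argument improves on Corollary \ref{cor}(c).

\begin{theorem}\label{smalld}
Under the hypotheses of Theorem \ref{main},
\[
|\PrePer(\phi,K)|\leq c\,ds\Bigl(1+\frac{\log s}{\log d}\Bigr).
\]
\end{theorem}

Earlier bounds come from two methods. The first uses unit equations. It gave bounds for the length of a finite orbit \cite{Ca,CP}, the results of \cite{Tr} quoted above, and the bound $|\Per(\phi,K)|\leq 2^{O(s)}d$ of Canci and Vishkautsan \cite{CV}. Canci, Troncoso and Vishkautsan \cite{CTV} replaced $2^{16s}$ by $3\cdot 7^{4s}$ in Troncoso's theorem. They also proved $|\PrePer(\phi,K)|\leq 2^{O(s)}d^2$, with $d$ in place of $d^2$ if there is a rational cycle of length at least two. All of these bounds are at least exponential in $s$.

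The second method is potential theory. Benedetto \cite{Be} proved a bound for polynomials which, for large $s$, has order $(d^2/\log d)\,s\log s$. Building on work of Baker \cite{Ba}, Yap \cite{Yap} obtained a bound $c(d)\,s\log s$ for all rational functions, with an ineffective constant $c(d)$; his theorem also counts points of small canonical height. For preperiodic points, Theorem \ref{smalld} shows that one can take $c(d)=O(d/\log d)$ when $s\geq d$. This saves a factor $d$ even for polynomials.

The term $d$ in Corollary \ref{cor}(c) is sharp. The threshold $cs$ in Theorem \ref{threshold} cannot be replaced by $3$, by $4$, or by any other constant, if the conclusion is to remain polynomial in $s$. We do not determine the optimal error term in Theorem \ref{main}: it lies between the orders $s\log s$ and $s^2$.

The proofs borrow several ideas. Writing local distances as positive kernels attached to nested families of sets, and comparing the places in $S$ through these kernels, is the idea behind the recent solution of the Erd\H{o}s--Tur\'an problem on prime factors of pairwise sums (Erd\H{o}s problem 126; see \cite{AB}). Corollary \ref{twosets} is a version of that quadratic bound, for two sets over a number field and with an error term. Corollary \ref{runge} is a form of Runge's method. For periodic points we use $p$-adic interpolation determinants as in \cite{HB}; determinants play a similar role for congruence-preserving sequences in \cite{De}. The proof of Theorem \ref{smalld} follows the global strategy of \cite{Ba,Be,Yap}, with new local estimates.

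Section \ref{prelim} sets up distances and discs at all places and proves the diophantine inequalities we need. Section \ref{secmain} proves Theorem \ref{main} and Corollary \ref{cor}. Theorems \ref{threshold} and \ref{smalld} are proved in Sections \ref{secthr} and \ref{secgreen}. Section \ref{secex} contains the examples behind the sharpness statements.

\section{Preliminaries}\label{prelim}

\subsection{Notation and definitions}

\begin{notation}
Throughout, $K,S,s,\phi,d$ are as in Theorem \ref{main}, and $X=\PrePer(\phi,K)$. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends a standard absolute value of $\QQ$, the local degree is $n_v$, and $\CC_v$ is the completion of $\bar K_v$. We put $\eps_v=1$ if $v$ is archimedean and $\eps_v=0$ otherwise. The standard norm on $\CC_v^2$ is the Euclidean norm in the first case and the maximum norm in the second. We write $x\wedge y=x_1y_2-x_2y_1$ and $t_+=\max\{t,0\}$.

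All constants implied by $\ll$, $\gg$ and $O(\cdot)$ are absolute. Adding places to $S$ preserves good reduction outside $S$. So, at the cost of enlarging $c$, \emph{we assume that $s$ exceeds a suitable absolute constant}.
\end{notation}

We will choose coordinates separately at each place.

\begin{definition}
A \emph{frame} is a family of matrices $g_v\in\SL_2(\bar K_v)$, almost all equal to the identity. It is an \emph{$S$-frame} if $g_v=1$ for all $v\notin S$. Given a frame, let $\|x\|_v$ be the standard norm of $g_vx$. In homogeneous coordinates, put
\[
\delta_v(x,y)=-n_v\log\frac{|x\wedge y|_v}{\|x\|_v\|y\|_v}\geq0\quad(x,y\in\PP^1(\CC_v)),\qquad
h(x)=\sum_v n_v\log\|x\|_v\quad (x\in\PP^1(K)).
\]
\end{definition}

The triangle inequality for the chordal metric and the product formula give
\begin{gather}
\min\{\delta_v(x,y),\delta_v(y,z)\}\leq\delta_v(x,z)+\eps_vn_v\log2,\label{tri}\\
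\sum_v\delta_v(x,y)=h(x)+h(y)\qquad(x\neq y\text{ in }\PP^1(K)).\label{prod}
\end{gather}
In particular at most one rational point $x$ has negative height, and then $|h(x)|\leq h(y)$ for all $y\neq x$. Put $h^+=1+|h|$. For a finite set $Y\subset\PP^1(K)$ define
\[
H(Y)=\sum_{x\in Y}h(x),\quad H^+(Y)=\sum_{x\in Y}h^+(x),\quad
E_v(Y)=\sum_{\{x,y\}\subset Y}\delta_v(x,y),\quad \gamma(Y)=\sum_{v\notin S}E_v(Y),
\]
where $\{x,y\}$ runs over two-element subsets. Then
\begin{equation}\label{total}
\gamma(Y)+\sum_{v\in S}E_v(Y)=(|Y|-1)H(Y).
\end{equation}
For disjoint finite sets $A,B$ put $\gamma(A,B)=\sum_{v\notin S}\sum_{x\in A,\,y\in B}\delta_v(x,y)$. We omit the braces around single points.

\begin{definition}
Fix a frame. For finite $v$ and $t>0$, the \emph{discs} of depth $t$ are the classes of the equivalence relation $\delta_v\geq t$. We define a measure $\nu_v$ on discs by
\[
\int F\dd\nu_v=\int_0^\infty\sum_{D\text{ of depth }t}F(D)\dd t.
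\]
For archimedean $v$, identify $\PP^1(\CC)$ with the unit sphere in $\RR^3$ so that $\delta_v(x,y)=-n_v\log\sin(\theta/2)$, where $\theta$ is the angle between $x$ and $y$. The \emph{discs} are the caps $\{x:x\cdot e\geq\tanh t\}$, with $e$ a unit vector and $t>0$. Here $\dd\nu_v=4n_v\cosh^2t\dd t\dd e$, where $\dd e$ is the uniform probability measure. In both cases put
\[
M_v(Y)=\int(|D\cap Y|-1)_+\dd\nu_v(D),\qquad M(Y)=\sum_{v\notin S}M_v(Y).
\]
\end{definition}

\begin{definition}
A frame is \emph{centered on $Y$ at $v$} if there are subsets $Y_1,\dots,Y_8$ of $Y$, not necessarily disjoint or distinct, such that $|Y_i|\geq|Y|/8$ and every disc at $v$ is disjoint from some $Y_i$.
\end{definition}

\begin{definition}
The \emph{level} $\lev(x)$ of $x\in X$ is the least $j\geq0$ for which $\phi^j(x)$ is periodic. Fix an integer $m$ that exceeds all levels and is divisible by all periods of points of $X$, and put $x^*=\phi^m(x)$. The \emph{root} of a tail point $x$ is $z_x=\phi^{\lev(x)-1}(x)$, the last tail point in its orbit.
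\end{definition}

\subsection{Results from geometry and arithmetic dynamics}

\begin{lemma}\label{discs}
For every place $v$, all points $x,y$ and every nonempty finite set $Z$,
\begin{enumerate}
\item[(a)] $\nu_v\{D:x,y\in D\}=\delta_v(x,y)$;
\item[(b)] $\nu_v\{D:x\in D,\ D\cap Z\neq\emptyset\}\ll\max_{z\in Z}\delta_v(x,z)+\eps_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are clear for finite $v$. For archimedean $v$, regard the sphere as the boundary of the Klein model of hyperbolic space, with center $o$. The discs are the boundaries at infinity of the half-spaces that do not contain $o$, and $\nu_v/n_v$ is the invariant measure on the bounding planes. By Crofton's formula (see \cite{Ro}), the planes separating two points $p,q$ have measure equal to the distance $|pq|$. So the half-spaces containing $p$ and $q$ but not $o$ have measure $(|op|+|oq|-|pq|)/2$. Let $p\to x$ and $q\to y$ along rays from $o$. By the hyperbolic law of cosines the limit is $-\log\sin(\theta/2)$, which proves (a).

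A cap with parameter $t$ that contains $x$ and $z$ satisfies $\log\cosh t\leq\delta_v(x,z)$. The caps containing $x$ have density $2n_v\cosh^2t\,(1-\tanh t)\leq4$ with respect to $\dd t$. This gives (b).
\end{proof}

In particular $E_v(Y)=\int\binom{|D\cap Y|}{2}\dd\nu_v$, and so $M(Y)\leq\gamma(Y)$.

\begin{theorem}[Yao and Yao \cite{YY}; see \cite{Le}]\label{yao}
Given a probability measure on $\RR^3$ with a continuous positive density, there are eight closed convex cones with a common apex, each of measure $1/8$, such that every closed half-space containing the apex contains one of the cones.
\end{theorem}

\begin{lemma}\label{center}
Let $Y\subset\PP^1(K)$ have $n>8$ elements. There is a frame that is centered on $Y$ at every place. At a finite place, the new distances between points of $Y$ can be taken to depend only on their distances in the identity frame.
\end{lemma}

\begin{proof}
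Let $v$ be finite, and write $\delta^0$ for the distance in the identity frame. Take the largest $t\geq0$ for which some $x_0\in Y$ satisfies $\delta^0(x,x_0)\geq t$ for more than $n/2$ points $x\in Y$. For almost all $v$ we have $t=0$, and we then take $g_v=1$. Otherwise, move $x_0$ to $[0:1]$ by a $v$-integral matrix of determinant one, and then apply $\operatorname{diag}(\rho^{-1},\rho)$ with $|\rho|_v^{2n_v}=e^{-t}$. This gives
\[
\delta_v(x,y)=\delta^0(x,y)+t-\min\{t,\delta^0(x,x_0)\}-\min\{t,\delta^0(y,x_0)\}.
\]
By the choice of $t$, each class of the relation $\delta_v>0$ contains at most $n/2$ points of $Y$. The classes can therefore be gathered into two groups, each with at least $n/4$ points of $Y$. No disc meets both groups.

Let $v$ be archimedean. Apply Theorem \ref{yao} to the average of $n$ Gaussians centered at the points of $Y$, and let their variance tend to $0$. The apexes approach the closed unit ball, so along a subsequence they converge to a point $o$ of that ball. We may also assume that the mass given to the $i$th cone by the Gaussian at $y$ converges, for all $i$ and $y$. Let $Y_i$ be the set of $y$ for which this limit is positive. Then $|Y_i|\geq n/8>1$, and every open half-space containing $o$ contains some $Y_i$. The point $o$ is not on the sphere, since it would then lie in an open half-space containing at most one point of $Y$. Now $\SL_2(\CC)$ acts transitively on the Klein model by projective maps, so we can move $o$ to the center. Each disc is then cut out by a closed half-space that does not contain $o$, and hence misses some $Y_i$.
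\end{proof}

Part (a) of the next lemma is standard, and part (b) is due to Troncoso \cite{Tr}. For a version of (d), see \cite[Lemma 4.1]{CP}.

\begin{lemma}\label{good}
Fix an $S$-frame and a place $v\notin S$.
\begin{enumerate}
\item[(a)] For $x,y\in\PP^1(\CC_v)$ we have $\delta_v(\phi(x),y)=\sum_{\phi(p)=y}\delta_v(x,p)$, the preimages being counted with multiplicity. In particular $\phi$ preserves the distances between periodic points.
\item[(b)] If $x\in X$ is a tail point and $P\in X$ is periodic with $P\neq x^*$, then $\delta_v(x,P)=0$.
\item[(c)] If $x\in X$ is a tail point, then $\sum_{y\in X,\ \lev(y)<\lev(x)}\delta_v(x,y)\leq\delta_v(z_x,z_x^*)$.
\item[(d)] If $\lev(x)\geq2$, then $\delta_v(x,z_x)=\delta_v(x,z_x^*)\leq\delta_v(z_x,z_x^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $v$-integral homogeneous lift $F$ of $\phi$ with unit resultant, and give all points coordinates of norm one. Then $\|F(x)\|_v=1$. By Gauss's lemma, the form $F(x)\wedge y$ in the variable $x$ is a unit times $\prod_p(x\wedge p)$. This proves the formula in (a), which holds equally for the iterates of $\phi$. It implies $\delta_v(\phi(x),\phi(x'))\geq\delta_v(x,x')$, and for periodic points equality follows by iterating.

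The points $x$ and $x^*$ are distinct preimages of $x^*$ under $\phi^m$, and $\phi^m(P)=P$. So $\delta_v(P,x^*)\geq\delta_v(P,x^*)+\delta_v(P,x)$, which is (b).

For (c), group the points $y$ according to the periodic point $P=\phi^{\lev(x)-1}(y)$. By (a), each group contributes at most $\delta_v(z_x,P)$. By (b), this vanishes unless $P=z_x^*$.

If $\lev(x)\geq2$, then (c) bounds both $\delta_v(x,z_x)$ and $\delta_v(x,z_x^*)$ by $\delta_v(z_x,z_x^*)$. They are then equal by \eqref{tri}.
\end{proof}

The following facts are used only in Section \ref{secgreen}. Let $\mathsf P_v$ be the Berkovich projective line over $\CC_v$, which is the Riemann sphere for archimedean $v$. The function $\delta_v$ extends to $\mathsf P_v\times\mathsf P_v$ through the spherical kernel, and \eqref{tri} still holds. For finite $v$, the discs of depth $t$ become the classes of the relation $\delta_v\geq t$ on the set $\{x:\delta_v(x,x)\geq t\}$, and Lemma \ref{discs} remains true.

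\begin{theorem}[see \cite{BR06} and {\cite[Chapter 10]{BR}}]\label{green}
Fix an $S$-frame. The canonical measure $\mu_v$ of $\phi$ is a probability measure on $\mathsf P_v$ with $\phi^*\mu_v=d\cdot\mu_v$ and $\phi_*\mu_v=\mu_v$. Its potential $u_v(x)=\int\delta_v(x,y)\dd\mu_v(y)$ is continuous. Put $I_v=\int u_v\dd\mu_v$. The normalized Arakelov--Green function
\[
G_v(x,y)=\delta_v(x,y)-u_v(x)-u_v(y)+I_v
\]
does not depend on the frame, and it has the following properties.
\begin{enumerate}
\item[(a)] $G_v(\phi(x),a)=\sum_{\phi(p)=a}G_v(x,p)$ for $x,a\in\mathsf P_v$, with multiplicities.
\item[(b)] $G_v=\delta_v\geq0$ for $v\notin S$.
\item[(c)] $\sum_vG_v(x,y)=0$ for distinct $x,y\in X$.
\end{enumerate}
\end{theorem}

\subsection{Main propositions}

The results of this subsection do not involve $\phi$. All sets are finite subsets of $\PP^1(K)$, and the frame is arbitrary unless stated otherwise.

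\begin{lemma}\label{heights}
We have $M_v(Y)\ll H^+(Y)$ for every $v$. There is an absolute constant $n_0>8$ such that, if $|Y|=n\geq n_0$, then $n\log n\ll H(Y)$ and $H^+(Y)\ll H(Y)$.
\end{lemma}

\begin{proof}
List $Y$ as $y_1,\dots,y_n$ in order of increasing height. By \eqref{prod}, $\delta_v(y_i,y_j)\leq2h(y_i)$ for $j<i$. The number $(|D\cap Y|-1)_+$ counts the $y_i\in D$ for which $D$ contains an earlier point. So Lemma \ref{discs}(b) gives the first claim.

At an archimedean place, two of $y_1,\dots,y_i$ make an angle $O(i^{-1/2})$. Hence $h(y_i)\geq\frac14\log i-O(1)$ for $i\geq2$. Since also $|h(y_1)|\leq h(y_2)\leq h(y_3)$, the other claims follow.
\end{proof}

\begin{proposition}\label{cauchy}
There is an absolute constant $c_0$ such that, for disjoint sets $A$ and $B$,
\[
\gamma(A)+\gamma(B)+(|B|-|A|)\bigl(H(A)-H(B)\bigr)\leq\gamma(A,B)+c_0sH^+(A\cup B).
\]
\end{proposition}

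\begin{proof}
For a disc $D$ put $i=|D\cap A|$ and $j=|D\cap B|$, and consider
\[
\binom i2+\binom j2-ij=\frac{(i-j)^2-(i+j)}2\geq-(i+j-1)_+ .
\]
Integrate the left side over the discs at all places. By \eqref{prod} the result is
\[
-(|B|-|A|)\bigl(H(A)-H(B)\bigr)-H(A\cup B).
\]
The places outside $S$ contribute $\gamma(A)+\gamma(B)-\gamma(A,B)$, and each $v\in S$ contributes at least $-M_v(A\cup B)$. Now apply Lemma \ref{heights}.
\end{proof}

Fix an absolute integer $c_1\geq\max\{2,4c_0\}$, and put $r=c_1s$ for the rest of the paper.

\begin{corollary}\label{runge}
If $C$ and $Z$ are disjoint, $|C|\leq s$ and $|Z|\geq r$, then
\[
|Z|\,H^+(C)\ll sH^+(Z)+\gamma(C,Z).
\]
\end{corollary}

\begin{proof}
By averaging over the $r$-element subsets of $Z$, we may assume that $|Z|=r$. Proposition \ref{cauchy} gives
\[
H(C)\leq H(Z)+\tfrac2r\gamma(C,Z)+\tfrac12H^+(C\cup Z).
\]
The remark after \eqref{prod} gives $H^+(C)\leq H(C)+2H^+(Z)$. Combine the two inequalities.
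\end{proof}

If $\alpha:Y\to\RR$ has sum zero, then \eqref{prod} and Lemma \ref{discs}(a) give
\begin{equation}\label{energy}
\sum_v\int\sum_{\substack{x,y\in D\cap Y\\ x\neq y}}\alpha(x)\alpha(y)\dd\nu_v(D)=-2\sum_{x\in Y}\alpha(x)^2h(x).
\end{equation}

\begin{proposition}\label{key}
If $|Y|\geq n_0$ and the frame is centered on $Y$ at every $v\in S$, then
\[
\sum_{v\in S}E_v(Y)\ll s^2H(Y)+sM(Y).
\]
\end{proposition}

\begin{proof}
Let $\alpha:Y\to[-7,7]$ have sum zero, and write $\alpha(D)$ for its sum over $D\cap Y$. The integrand in \eqref{energy} vanishes if $|D\cap Y|\leq1$. Otherwise it is at least $\alpha(D)^2-98(|D\cap Y|-1)$. By Lemma \ref{heights},
\begin{equation}\label{squares}
\sum_v\int_{|D\cap Y|\geq2}\alpha(D)^2\dd\nu_v\ll H^+(Y)+\sum_vM_v(Y)\ll sH(Y)+M(Y).
\end{equation}
Fix $v\in S$, with its subsets $Y_1,\dots,Y_8$, and put $\alpha_i=1-(|Y|/|Y_i|)\mathbf 1_{Y_i}$. Each disc $D$ at $v$ misses some $Y_i$, and then $\alpha_i(D)=|D\cap Y|$. Applying \eqref{squares} to these eight functions gives $E_v(Y)\ll sH(Y)+M(Y)$. Now sum over $v\in S$.
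\end{proof}

\begin{corollary}\label{twosets}
Let $A$ and $B$ be disjoint sets with $n\geq n_0$ elements each. Suppose that the frame is centered on $Y=A\cup B$ at every $v\in S$, and that $\gamma(A,B)\ll sH(Y)$. Then $n\ll s^2$.
\end{corollary}

\begin{proof}
Proposition \ref{cauchy} gives $M(Y)\leq\gamma(Y)\ll sH(Y)$. By \eqref{total} and Proposition \ref{key}, $(2n-1)H(Y)\ll s^2H(Y)$. Finally, $H(Y)>0$ by Lemma \ref{heights}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

\subsection{Tail points}

Given an $S$-frame and a set $B\subset X$ of tail points, put
\[
W(B)=\sum_{x\in B}\gamma(z_x,z_x^*).
\]
We say that $C\subset X$ \emph{lies below} $B$ if every point of $C$ has smaller level than every point of $B$. Lemma \ref{good}(c) gives
\begin{equation}\label{below}
\gamma(C,B)\leq W(B)\qquad\text{if $C$ lies below $B$.}
\end{equation}
To use this in Corollary \ref{twosets}, we must bound $W(B)$ by the heights of the points of $B$ themselves.

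\begin{lemma}\label{roots}
Let $B\subset X$ consist of $n\geq rs$ points of level at least $2$. In any $S$-frame we have $W(B)\ll sH^+(B)$. Moreover, $H^+(C)\ll sH^+(B)/n$ for every set $C$ of at most $s$ points lying below $B$.
\end{lemma}

\begin{proof}
Write $W=W(B)$. For $C$ as in the statement, Corollary \ref{runge} and \eqref{below} give
\begin{equation}\label{lowC}
H^+(C)\ll\bigl(sH^+(B)+W\bigr)/n.
\end{equation}
So it is enough to bound $W$. For $y\in X$ of level $0$ or $1$, let $B_y$ be the set of $x\in B$ with $y\in\{z_x,z_x^*\}$. Then
\[
\sum_y|B_y|=2n,\qquad W\leq\sum_y|B_y|\,h^+(y).
\]
We split the last sum into three parts.

First consider the $y$ with $|B_y|<r$. The weights $|B_y|$ are at most $2n/s$, and their sum is at most $2n$. So this part is at most $2n/s$ times the sum of the $s$ largest values of $h^+(y)$ (or of all of them, if there are fewer). By \eqref{lowC} it is $O(H^+(B)+W/s)$.

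Next let $z$ have level $1$ and $|B_z|\geq r$. Let $Z$ consist of $r$ points of $B_z$ with the smallest values of $h^+$, and put $C=\{z,z^*\}$. For $v\notin S$, choose $x_0\in Z$ with $\delta_v(x_0,z)$ maximal. Then $\delta_v(x_0,z)\leq\delta_v(z,z^*)$ by Lemma \ref{good}(d), and $\delta_v(x,z)\leq\delta_v(x,x_0)$ for the other $x\in Z$. Using Lemma \ref{good}(d) again, we get
\[
\gamma(C,Z)=2\gamma(z,Z)\leq2\gamma(z,z^*)+2\gamma(Z)\leq2H^+(C)+2rH^+(Z).
\]
Corollary \ref{runge} now gives $rH^+(C)\ll rH^+(Z)+H^+(C)$. As $r$ is large,
\[
h^+(z)\ll H^+(Z)\leq rH^+(B_z)/|B_z|.
\]
The sets $B_z$ are disjoint, so this part is $O(sH^+(B))$. Together with the first part, this shows that
\begin{equation}\label{rootsum}
\sum_{x\in B}h^+(z_x)\ll sH^+(B)+W/s.
\end{equation}

Finally let $P$ be periodic with $|B_P|\geq r$. For $x\in B_P$ we have $\gamma(x,P)=\gamma(x,z_x)\leq h^+(x)+h^+(z_x)$. By Corollary \ref{runge},
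\[
|B_P|\,h^+(P)\ll sH^+(B_P)+\sum_{x\in B_P}h^+(z_x).
\]
Sum this over $P$ and use \eqref{rootsum}. Altogether $W\ll sH^+(B)+W/s$, and the lemma follows because $s$ is large.
\end{proof}

\begin{proposition}\label{tails}
Let $A,B\subset X$ be disjoint sets with $n$ elements each. Then $n\ll s^2$ in each of the following cases.
\begin{enumerate}
\item[(a)] $B$ consists of tail points, and $A$ of periodic points outside $B^*=\{x^*:x\in B\}$.
\item[(b)] The points of $B$ have level at least $2$, and $A$ lies below $B$.
\item[(c)] All points of $A\cup B$ have the same level $L\geq1$, and $\phi(A)\cap\phi(B)=\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $n\geq\max\{rs,n_0\}$. Choose an $S$-frame centered on $Y=A\cup B$ at all $v\in S$, and write $H=H(Y)$. Recall that $H^+(Y)\ll H$. By Corollary \ref{twosets} it suffices to show that $\gamma(A,B)\ll sH$. In case (a) we have $\gamma(A,B)=0$ by Lemma \ref{good}(b). Case (b) follows from \eqref{below} and Lemma \ref{roots}.

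In case (c) we first claim that
\begin{equation}\label{claim}
W(Y)\ll sH,\qquad H^+(C)\ll sH/n\quad\text{if $C$ lies below $Y$ and $|C|\leq s$.}
\end{equation}
For $L\geq2$ this is Lemma \ref{roots}. If $L=1$, then $\phi(x^*)=\phi(x)$ for $x\in Y$, so $A^*\cap B^*=\emptyset$. Every periodic point $P$ therefore has $\gamma(P,A)=0$ or $\gamma(P,B)=0$. Splitting $C$ accordingly and applying Corollary \ref{runge}, we get the second bound. In particular $h^+(x^*)\ll sH/n$ for $x\in Y$. Since $W(Y)\leq\sum_{x\in Y}(h^+(x)+h^+(x^*))$, the first bound follows.

For $y\in\phi(Y)$ put $F_y=Y\cap\phi^{-1}(y)$. Lemma \ref{good}(a) gives
\[
\gamma(F_y,F_{y'})\leq\min\{|F_y|,|F_{y'}|\}\,\gamma(y,y')\qquad(y\neq y').
\]
Put $C_j=\{y:|F_y|\geq j\}$ for $j\geq1$. Since $\phi(A)\cap\phi(B)=\emptyset$, it follows that $\gamma(A,B)\leq\sum_j\gamma(C_j)$. Partition $Y$ into sets $Z_j$ such that $\phi$ maps $Z_j$ bijectively onto $C_j$.

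If $|C_j|\leq s$, then $\gamma(C_j)\leq|C_j|H^+(C_j)\ll s|C_j|H/n$ by \eqref{total} and \eqref{claim}. If $|C_j|>s$, then averaging \eqref{claim} over $s$-element subsets gives $H^+(C_j)\ll|C_j|H/n$. Proposition \ref{cauchy}, applied to $C_j$ and $Z_j$, and \eqref{below} then give
\[
\gamma(C_j)\ll W(Z_j)+sH^+(Z_j)+s|C_j|H/n.
\]
As $\sum_j|C_j|=2n$, we conclude that $\gamma(A,B)\ll W(Y)+sH\ll sH$.
\end{proof}

\subsection{Periodic points}

Call $Y\subset\Per(\phi,K)$ an \emph{$(a,b)$-set} if $|Y|=ab$ and no nonzero form of bidegree $(a-1,b-1)$ on $\PP^1\times\PP^1$ vanishes at all the points $(x,\phi(x))$ with $x\in Y$. Equivalently, the square matrix of values of the $ab$ monomials of this bidegree at these points is nonsingular.

\begin{proposition}\label{box}
If there is an $(a,b)$-set with $a,b\geq2$, then $ab\ll s^2$.
\end{proposition}

\begin{proof}
Let $Y$ be such a set. We may assume that $n=ab$ is large. The only property of the bijection $\phi:Y\to\phi(Y)$ that we use is that it preserves distances at the places outside $S$. The situation is thus symmetric in the two factors, and we may assume that $b\leq a$, so that $b\leq\sqrt n$.

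Choose one frame centered on $Y$ and a second frame centered on $\phi(Y)$, both at all places. We write $\delta_v,E_v,M_v,M,H$ for the quantities attached to $Y$ in the first frame. We write $E_v',H'$ for those attached to $\phi(Y)$ in the second frame, and $\delta_v'(x,y)$ for the distance between $\phi(x)$ and $\phi(y)$ in that frame. By Lemmas \ref{center} and \ref{good}(a), we can arrange that
\begin{equation}\label{isom}
\delta_v=\delta_v'\ \text{ on }Y\qquad(v\notin S).
\end{equation}
Put $T=H+H'>0$ and $E=\sum_{v\in S}(E_v+E_v')$.

\smallskip
\emph{Step 1: $M\ll(s+b)T$.}
Choose homogeneous coordinates in $K$ for all the points, and let $\Delta\in K^*$ be the determinant of the matrix of monomials. Let $\Delta_v$ be the determinant obtained after applying the two frames at $v$ and scaling all coordinate vectors to norm one. Put $\theta_v=-n_v\log|\Delta_v|_v$. The group $\SL_2\times\SL_2$ acts on forms of a given bidegree with determinant one. So the product formula gives
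\begin{equation}\label{detsum}
\sum_v\theta_v=(a-1)H+(b-1)H'.
\end{equation}

Let $v\in S$. Group the columns into $b$ blocks, according to the monomial in the second variable, and take the Laplace expansion. It has at most $b^n$ terms, indexed by the ordered partitions of $Y$ into sets $Z_1,\dots,Z_b$ of size $a$. By Vandermonde's formula, each term has absolute value at most $\exp(-\sum_jE_v(Z_j)/n_v)$. If $k_1,\dots,k_b$ are nonnegative integers with sum $k$, then convexity gives
\[
\sum_j\binom{k_j}2\geq\frac1b\binom k2-(k-1)_+ .
\]
Integrating over discs and using Lemma \ref{heights}, we obtain
\begin{equation}\label{detbad}
\theta_v\geq E_v/b-M_v-2n\log b\geq E_v/b-O(H)\qquad(v\in S).
\end{equation}

Now let $v\notin S$, and put $\psi(k)=\sum_{0\leq i<k}\lceil i/b\rceil$. We claim that
\begin{equation}\label{detgood}
\theta_v\geq\int\psi(|D\cap Y|)\dd\nu_v(D).
\end{equation}
Work in a finite extension of $K_v$ over which the frames are defined, with valuation ring $\mathcal O$ and uniformizer $\pi$. Group the rows according to the residue class of the first coordinate. By \eqref{isom}, the second coordinates in a group also lie in one residue class. By Laplace expansion it suffices to treat the minors formed from one group, and there we can divide by unit coordinates and pass to affine charts. So \eqref{detgood} follows from this assertion:

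\begin{quote}
Let $(\xi_i,\eta_i)\in\mathcal O^2$ for $1\leq i\leq k$, with the $\xi_i$ distinct and $\ord(\eta_i-\eta_j)\geq\ord(\xi_i-\xi_j)$. Let $P_1,\dots,P_k\in\mathcal O[\xi,\eta]$ have degree less than $b$ in $\eta$. Then $\ord\det(P_j(\xi_i,\eta_i))\geq\sum_{t\geq1}\sum_Z\psi(|Z|)$, where $Z$ runs over the classes of the $\xi_i$ modulo $\pi^t$.
\end{quote}

We use induction on the largest value of $\ord(\xi_i-\xi_j)$ with $i\neq j$. There is nothing to prove if it is $0$ or if $k=1$. By Laplace expansion we may assume that all the $\xi_i$ are congruent modulo $\pi$. Substitute $\xi=\xi_1+\pi\xi'$ and $\eta=\eta_1+\pi\eta'$. Each $P_j$ becomes an $\mathcal O$-linear combination of the terms $\pi^{e+f}\xi'^e\eta'^f$ with $f<b$. Expand the determinant multilinearly; only choices of $k$ distinct monomials contribute. At most $1+tb$ of the monomials have total degree at most $t$, so the total degrees of $k$ distinct ones add up to at least $\psi(k)$. This supplies the term $t=1$. The inductive hypothesis for the points $(\xi_i',\eta_i')$ supplies the other terms, and \eqref{detgood} is proved.

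For $i=1,2,\dots$, the numbers $\lceil i/b\rceil-i/b$ run periodically through $(b-1)/b,\dots,1/b,0$. Every initial segment of this sequence has mean at least $(b-1)/(2b)\geq1/4$. Hence $\psi(k)\geq\frac1b\binom k2+\frac14(k-1)_+$, and $\theta_v\geq E_v/b+M_v/4$ for $v\notin S$. With \eqref{total}, \eqref{detsum} and \eqref{detbad}, this gives
\[
(a-1)H+(b-1)H'\geq\frac{n-1}bH+\frac M4-O(sH).
\]
Since $(n-1)/b\geq a-1$, Step 1 follows.

\smallskip
\emph{Step 2: $\gamma(Y)\ll E$.}
For $\beta\in K^*$ let $\hgt(\beta)=\sum_vn_v(\log|\beta|_v)_+$. For a quadruple $q=(x_1,x_2,x_3,x_4)$ of distinct points of $Y$, put
\[
\chi(q)=\frac{(x_1\wedge x_2)(x_3\wedge x_4)}{(x_1\wedge x_3)(x_2\wedge x_4)},
\qquad\text{so that}\qquad
1-\chi(q)=\frac{(x_1\wedge x_4)(x_2\wedge x_3)}{(x_1\wedge x_3)(x_2\wedge x_4)}.
\]
Let $\chi'(q)$ be the same cross-ratio of the points $\phi(x_i)$. Call $q$ \emph{generic} if $\chi'\neq\chi$, that is, if $\phi$ does not agree on $q$ with a M\"obius transformation.

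By \eqref{isom}, $\beta_1=\chi'/\chi$ and $\beta_2=(1-\chi')/(1-\chi)$ are $S$-units. If $q$ is generic, then $\beta_1\neq\beta_2$ and $\chi=(1-\beta_2)/(\beta_1-\beta_2)$. Hence
\[
\hgt(\chi(q))\leq\hgt(\beta_1)+\hgt(\beta_2)+[K:\QQ]\log2
\ll[K:\QQ]+\sum_{v\in S}\sum_{i<j}(\delta_v+\delta_v')(x_i,x_j).
\]
At each archimedean place, a fixed positive proportion of $Y$ lies in a set on which $\delta_v\geq1$. Thus $n^2[K:\QQ]\ll E$, and the sum of $\hgt(\chi(q))$ over the generic quadruples is $O(n^2E)$.

Suppose instead that $\phi$ agrees on $q$ with a M\"obius transformation $\sigma$. Forms of bidegree $(a-1,b-1)$ restrict on the graph of $\sigma$ to binary forms of degree $a+b-2$. Since $Y$ is an $(a,b)$-set, it follows that $\phi=\sigma$ at no more than $a+b-1$ points of $Y$. There remain at least $(a-1)(b-1)\geq n/4$ points $z\in Y$. For each of them,
\[
\chi(q)=\chi(x_1,x_2,z,x_4)\,\chi(x_1,z,x_3,x_4),
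\]
and both quadruples on the right are generic. Take heights and average over $z$. As $q$ and $z$ vary, each generic quadruple occurs at most $2n$ times. So the sum over \emph{all} quadruples satisfies
\begin{equation}\label{crsum}
\sum_q\hgt(\chi(q))\ll n^2E.
\end{equation}

For a lower bound, let $v\notin S$. Then
\[
-n_v\log|\chi(q)|_v=\int\bigl(\mathbf 1_D(x_1)-\mathbf 1_D(x_4)\bigr)\bigl(\mathbf 1_D(x_2)-\mathbf 1_D(x_3)\bigr)\dd\nu_v(D).
\]
The integrand is negative only if $D\cap q$ is $\{x_1,x_3\}$ or $\{x_2,x_4\}$. Two discs at $v$ are nested or disjoint, so this never happens if some disc meets $q$ in exactly $\{x_1,x_2\}$. Therefore
\[
\hgt(\chi(q))=\hgt(1/\chi(q))\geq\sum_{v\notin S}\nu_v\{D:D\cap q=\{x_1,x_2\}\}.
\]
Each disc misses at least $n/8$ points of $Y$. So the sum of the right side over $q$ is $\gg n^2\gamma(Y)$. Comparing with \eqref{crsum} completes Step 2.

\smallskip
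By \eqref{isom}, the quantities $\gamma$ and $M$ are the same for $Y$ and for $\phi(Y)$. Using in turn \eqref{total}, Step 2, Proposition \ref{key} for both sets, and Step 1, we get
\[
(n-1)T=2\gamma(Y)+E\ll E\ll s^2T+sM\ll(s^2+s\sqrt n)\,T.
\]
Hence $n\ll s^2$.
\end{proof}

\begin{proposition}\label{periodic}
There is $\sigma\in\PGL_2(K)$ such that $\phi=\sigma$ at all but $O(s^2)$ points of $\Per(\phi,K)$.
\end{proposition}

\begin{proof}
By Proposition \ref{box}, there is an integer $N$ with $2\leq N\ll s^2$ such that every $(a,b)$-set with $a,b\geq2$ has fewer than $N$ elements. We may assume that $|\Per(\phi,K)|\geq3N$.

There is no $(N,2)$-set. By linear algebra, some nonzero form $F_1(x)y_2-F_2(x)y_1$ over $K$, of bidegree $(N-1,1)$, therefore vanishes at $(x,\phi(x))$ for every $x\in\Per(\phi,K)$. Cancelling the common factor of $F_1$ and $F_2$ gives a map $\sigma=[F_1:F_2]$ of degree $e<N$. It agrees with $\phi$ at all but at most $N-1$ rational periodic points, hence at more than $2N$ of them. Since $\phi$ is injective on periodic points, $e\geq1$.

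Suppose that $e\geq2$. Put $b=\lceil N/e\rceil\geq2$, so that $N\leq eb<2N$, and choose $eb$ periodic points at which $\phi=\sigma$. A form of bidegree $(e-1,b-1)$ restricts on the graph of $\sigma$ to a binary form of degree $eb-1$. If it vanishes at the chosen points, it vanishes on the whole graph. The graph is irreducible of bidegree $(e,1)$, so the form is zero. Thus the chosen points form an $(e,b)$-set, contrary to the choice of $N$. Hence $e=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a positive integer $n\ll s^2$ that exceeds the bounds in Proposition \ref{tails}. We may assume that $|X|\geq6n$. Let $L$ be the least integer such that at least $2n$ points of $X$ have level at most $L$. Fewer than $2n$ points have level less than $L$. Fewer than $n$ points have level greater than $L$: this follows from Proposition \ref{tails}(a) if $L=0$, and from Proposition \ref{tails}(b) if $L\geq1$. So the set $X_L$ of points of level $L$ omits fewer than $3n$ points of $X$, and $|X_L|>3n$.

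If $L=0$, Proposition \ref{periodic} gives alternative (a). Suppose that $L\geq1$, and partition $X_L$ into the fibers of $\phi$. If every fiber had fewer than $n$ points, some union of fibers would have between $n$ and $2n$ points. Its complement would have more than $n$ points, contradicting Proposition \ref{tails}(c). So some fiber has at least $n$ points. By the same proposition, its complement in $X_L$ has fewer than $n$ points. This gives alternative (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Parts (a) and (b) are immediate. For (c), note that a map of degree $d\geq2$ agrees with a map of degree at most one at no more than $d+1$ points.
\end{proof}

\section{Proof of Theorem \ref{threshold}}\label{secthr}

We need a variant of Corollary \ref{twosets} in which one of the sets is much smaller than the other.

\begin{proposition}\label{unbalanced}
There is an absolute integer $c_2$ with the following property. Let $A,B\subset\PP^1(K)$ be disjoint finite sets with $|B|=c_2s$, and suppose that $\gamma(A,B)=0$ in the identity frame. Then $|A|\ll s^2\log s$.
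\end{proposition}

\begin{proof}
Put $k=c_2s$, where $c_2\geq c_1$ will be chosen below. Take an $S$-frame centered on $B$ at every $v\in S$. After discarding at most one point, we may assume that $h\geq0$ on $A$. For $x\in A$ and $v\in S$ put
\[
\tau_v(x)=\nu_v\{D:x\in D,\ D\cap B\neq\emptyset\},\qquad\tau(x)=\sum_{v\in S}\tau_v(x).
\]
By \eqref{prod}, $\tau(x)\geq h(x)+h(y)$ for each $y\in B$. By Corollary \ref{runge}, $h^+(x)\ll H^+(B)$. Lemmas \ref{discs}(b) and \ref{heights} now give
\begin{equation}\label{range}
\tau(x)\geq H(B)/k>0,\qquad\tau_v(x)\ll H(B).
\end{equation}

For each $v\in S$, partition $A$ into \emph{cells} according to a point $y\in B$ that maximizes $\delta_v(x,y)$. If $v$ is archimedean, divide each cell further into $O(1)$ pieces on which $\delta_v\geq1$. There are $O(k)$ cells at $v$. By \eqref{tri} and Lemma \ref{discs}(b), two points of the same cell satisfy
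\begin{equation}\label{cell}
\delta_v(x,x')\gg\min\{\tau_v(x),\tau_v(x')\}.
\end{equation}

Give the pair $(x,v)\in A\times S$ the weight $\tau_v(x)/\tau(x)$, and keep only the pairs of weight at least $1/(2s)$. Their total weight is at least $|A|/2$. Sort them into classes according to $v$, the cell of $x$ at $v$, and the integral power $t$ of $2$ with $t\leq\tau_v(x)<2t$. By \eqref{range} there are $O(sk\log k)$ classes. So it suffices to show that each class has total weight $O(1)$.

Fix a class, with its data $v$ and $t$. Let $A'\subset A$ be its set of points, $\alpha(x)\in[1/(2s),1]$ their weights, and $R$ the total weight. Then $|A'|\leq2sR$. Let $B_i$ be one of the eight subsets of $B$ given by the centering at $v$. Put $\beta=R/|B_i|\leq8R/k$, and extend $\alpha$ to $A'\cup B_i$ by giving it the value $-\beta$ on $B_i$.

We apply \eqref{energy} to $\alpha$. Its right side is at most $0$, because $h\geq0$ on $A'$ and $H(B_i)\geq0$. The integrand is nonnegative for a disc that misses $A'$ or $B_i$, and in particular for every disc at a place outside $S$. Suppose that $D$ contains $j\geq1$ points of $B_i$, and that $D\cap A'$ has weight $\beta w$. Then the integrand is
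\[
\beta^2\bigl((w-j)(w-j+1)-w\bigr)-\sum_{x\in D\cap A'}\alpha(x)^2\ \geq\ -\sum_{x\in D\cap A'}\bigl(\alpha(x)^2+2\beta\alpha(x)\bigr),
\]
because $(w-j)(w-j+1)\geq-w$ for $w\geq0$. Since $\alpha(x)\tau(x)<2t$, it follows that
\[
\sum_{\substack{x,x'\in A'\\x\neq x'}}\alpha(x)\alpha(x')\,\nu_v\{D:x,x'\in D,\ D\cap B_i=\emptyset\}
\leq2t\,(R+2\beta|A'|)\ll t\Bigl(R+\frac{R^2}{c_2}\Bigr).
\]
Now sum over $i$. Every disc at $v$ misses some $B_i$, so \eqref{cell} gives $R^2-\sum_{x\in A'}\alpha(x)^2\ll R+R^2/c_2$. Hence $R^2\ll R+R^2/c_2$, with an implied constant independent of $c_2$. For large $c_2$ we get $R\ll1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
For (a), choose a set $B$ of $c_2s$ rational tail points. By Lemma \ref{good}(b), Proposition \ref{unbalanced} applies to $A=\Per(\phi,K)\setminus B^*$, and $|B^*|\leq c_2s$.

For (b), choose two disjoint sets $B,B'$ of $c_2s$ rational periodic points each. By Lemma \ref{good}(b), every rational tail point $x$ has $\gamma(x,B)=0$ or $\gamma(x,B')=0$. Now apply Proposition \ref{unbalanced} twice.
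\end{proof}

\section{Proof of Theorem \ref{smalld} using Arakelov--Green functions}\label{secgreen}

If $d=2$ we replace $\phi$ by $\phi^2$, which has the same preperiodic points and has good reduction outside $S$. So we assume that $d\geq3$. Fix an $S$-frame and use the notation of Theorem \ref{green}. In the next two lemmas the place $v$ is fixed and is omitted from the notation.

Lemma \ref{discs}(a) gives
\begin{equation}\label{uI}
u(x)=\int_{D\ni x}\mu(D)\dd\nu(D),\qquad I=\int\mu(D)^2\dd\nu(D).
\end{equation}
For archimedean $v$, the caps with parameter $t$ have mean $\mu$-mass $(1-\tanh t)/2$. So the Cauchy--Schwarz inequality gives $I\geq n_v\int_0^\infty e^{-2t}\dd t=n_v/2$. Thus, at every place, $\eps_v\leq 2I$ and the error term in \eqref{tri} is at most $2I$.

\begin{lemma}\label{quant}
Let $Y\subset\PP^1(K)$ be nonempty with $|Y|\leq d^j$, where $j\geq1$. Then
\[
\int\max_{y\in Y}\delta(x,y)\dd\mu(x)\ll jdI.
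\]
\end{lemma}

\begin{proof}
Sums over $p$ and $p'$ will run over the preimages, with multiplicity, of points $a$ and $a'$ of $\mathsf P_v$. The relation $\phi^*\mu=d\cdot\mu$ says that $\int\sum_pf(p)\dd\mu(a)=d\int f\dd\mu$. Put $U=\max u$, so that $G\geq-2U$.

Let $\omega$ be the Dirac mass at the Gauss point of the frame, or the uniform probability measure on the sphere if $v$ is archimedean. Then $\int\delta(x,p)\dd\omega(x)$ does not depend on $p$, and so $\int G(x,p)\dd\omega(x)=I-u(p)$. Integrating Theorem \ref{green}(a) against $\omega$ gives $0\leq\sum_pu(p)\leq dI+2U$. Substituting this back into Theorem \ref{green}(a), we find
\begin{equation}\label{pull}
\sum_p\delta(x,p)=\delta(\phi(x),a)+d\,u(x)+\vartheta,\qquad|\vartheta|\leq2U+dI.
\end{equation}

Take $x$ with $u(x)=U$. For all $a$ and $a'$, \eqref{pull} and \eqref{tri} give
\[
(d-2)U-dI\leq\min\Bigl\{\sum_p\delta(x,p),\sum_{p'}\delta(x,p')\Bigr\}
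\leq\sum_{p,p'}\min\{\delta(x,p),\delta(x,p')\}\leq\sum_{p,p'}\bigl(\delta(p,p')+2I\bigr).
\]
The integral of the right side over $a$ and $a'$ with respect to $\mu$ is $3d^2I$. Since $d\geq3$, we get $U\ll dI$. Thus $\vartheta=O(dI)$ in \eqref{pull}.

Similarly, for all $x$, $y$ and $a$ we have $\min\{\sum_p\delta(y,p),\delta(y,x)\}\leq\sum_p\delta(x,p)+2dI$. Apply \eqref{pull} on the left and integrate over $a$. This gives
\begin{equation}\label{near}
\min\{d\,u(y),\delta(y,x)\}\leq d\,u(x)+O(dI).
\end{equation}

Put $\kappa(x)=d\,u(x)+c_3dI$, where $c_3$ is a large absolute constant. We claim that, for all $y$ and $a$,
\begin{equation}\label{onestep}
\sum_p\bigl(\delta(y,p)-\kappa(p)\bigr)_+\leq\delta(\phi(y),a).
\end{equation}
We may assume that $\delta(y,p_0)>\kappa(p_0)$ for some preimage $p_0$. Then \eqref{near} forces $d\,u(y)\leq d\,u(p_0)+O(dI)$. The left side of \eqref{onestep} is at most $\sum_p\delta(y,p)-\kappa(p_0)$. By \eqref{pull}, this is at most $\delta(\phi(y),a)+O(dI)-c_3dI$, which proves the claim.

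Now put
\[
T_i(x)=\sum_{0\leq l<i}\kappa(\phi^l(x)),\qquad J_i(y)=\int\bigl(\delta(y,x)-T_i(x)\bigr)_+\dd\mu(x).
\]
Then $J_0=u\leq U$. For $t\geq0$ and any numbers $t_p$ we have $\sum_p(t_p-t)_+\leq(\sum_p(t_p)_+-t)_+$. So \eqref{onestep} gives
\[
J_i(y)=\frac1d\int\sum_p\bigl(\delta(y,p)-\kappa(p)-T_{i-1}(a)\bigr)_+\dd\mu(a)\leq\frac1dJ_{i-1}(\phi(y)).
\]
Hence $J_j\leq U/d^j$. Finally, by the invariance of $\mu$,
\[
\int\max_{y\in Y}\delta(x,y)\dd\mu(x)\leq\int T_j\dd\mu+\sum_{y\in Y}J_j(y)\leq j(1+c_3)dI+U\ll jdI.\qedhere
\]
\end{proof}

\begin{lemma}\label{local}
Let $Y\subset\PP^1(K)$ have $n$ elements, where $2\leq n\leq d^j$. Then
\[
\sum_{\substack{x,y\in Y\\x\neq y}}G(x,y)\geq n(n-1)\int_{D\cap Y=\emptyset}\mu(D)^2\dd\nu(D)-O(njdI).
\]
\end{lemma}

\begin{proof}
Put $k=|D\cap Y|$ and $w=\mu(D)$. By \eqref{uI}, the left side is the integral over all discs of
\[
Q=k(k-1)-2(n-1)kw+n(n-1)w^2=n(n-1)\Bigl(w-\frac kn\Bigr)^2-\frac{k(n-k)}n.
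\]
The discs with $k=0$ give the main term. For the others we claim that $Q\geq-4nw$. This is clear if $k=1$. If $k\geq2$ and $k\geq4nw$, the first expression shows that $Q\geq0$. If $k<4nw$, the second shows that $Q\geq-k>-4nw$. It remains to note that, by Lemmas \ref{discs}(b) and \ref{quant},
\[
\int_{D\cap Y\neq\emptyset}\mu(D)\dd\nu(D)=\int\nu\{D:x\in D,\ D\cap Y\neq\emptyset\}\dd\mu(x)\ll jdI.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{smalld}]
We may assume that $N=|X|>8$. Put $j=\lceil\log N/\log d\rceil$, and take an $S$-frame centered on $X$ at every place of $S$. Choose $v_0\in S$ with $I_{v_0}$ maximal. Since $S$ contains an archimedean place, $I_{v_0}>0$. By \eqref{uI} and the centering at $v_0$, there is $Y\subset X$ with $n=|Y|\geq N/8$ and
\[
\int_{D\cap Y=\emptyset}\mu_{v_0}(D)^2\dd\nu_{v_0}(D)\geq I_{v_0}/8.
\]
Apply Lemma \ref{local} to $Y$ at each place of $S$. By parts (b) and (c) of Theorem \ref{green},
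\[
0=\sum_v\sum_{\substack{x,y\in Y\\x\neq y}}G_v(x,y)\geq\frac{n(n-1)}8I_{v_0}-O(snjdI_{v_0}).
\]
Hence $N\ll dsj$. Writing $N=dst$, we get $t\ll1+(\log s+(\log t)_+)/\log d$, and therefore $t\ll1+\log s/\log d$.
\end{proof}

\section{Examples}\label{secex}

The first example shows that both alternatives in Theorem \ref{main} occur, and that the term $d$ in Corollary \ref{cor}(c) is needed.

\begin{example}
Take $K=\QQ$ and $S=\{\infty\}$, and put $f(z)=z(z-1)\cdots(z-d+1)$. The polynomial $z+f(z)$ has the $d+1$ fixed points $0,1,\dots,d-1,\infty$. The polynomial $f$ fixes $0$ and $\infty$, and it sends the $d-1$ tail points $1,\dots,d-1$ to $0$.
\end{example}

The other examples come from one construction. Let $A,B\subset\ZZ$ be nonempty finite sets such that $a-b$ is an $S$-unit for all $a\in A$ and $b\in B$, and fix $a_0\in A$. The polynomials $f_A=\prod_{a\in A}(z-a)$ and $f_B=\prod_{b\in B}(z-b)$ generate the unit ideal over the ring of $S$-integers. So there is a monic polynomial $\phi$ of degree $|A|+|B|$, with $S$-integral coefficients, such that
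\[
\phi\equiv z\pmod{f_A},\qquad\phi\equiv a_0\pmod{f_B}.
\]
It has good reduction outside $S$, and $A\subset\Per(\phi,\QQ)$ and $B\subset\Tail(\phi,\QQ)$.

\begin{example}
Let $A=\{1,\dots,n\}$ and $B=\{n+1,\dots,2n\}$, and let $S$ consist of $\infty$ and the primes below $2n$. Then $\phi$ has at least $n\gg s\log s$ rational periodic points and at least $n$ rational tail points. So the bounds in Theorem \ref{main}, Corollary \ref{cor}(a) and Theorem \ref{threshold} cannot be replaced by $o(s\log s)$.
\end{example}

The last example shows that a fixed number of tail points, or of periodic points, does not yield a bound that is polynomial in $s$ and independent of $d$. The counting argument is that of Erd\H{o}s, Stewart and Tijdeman \cite{EST}.

\begin{example}
Fix $k\geq1$ and let $y\to\infty$. Let $S$ consist of $\infty$ and the $\pi(y)$ primes up to $y$. Put $N=\exp(y^{1/(4k)})$ and $l=\lfloor\log N/\log y\rfloor$. Counting products of $l$ primes, we see that the number of integers in $[1,N]$ that are $S$-units is at least
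\[
(\pi(y)/l)^l\geq N^{1-1/(4k)-o(1)}.
\]
These integers have at least $N^{k-1/4-o(1)}$ subsets of size $k$, and the subsets fall into at most $N^{k-1}$ classes under translation. Hence there are sets $A,B\subset\ZZ$, with $|B|=k$ and $|A|\geq N^{1/2}$, such that all the differences $a-b$ are $S$-units. For large $y$, the resulting map has at least $k$ rational tail points and at least $\exp(s^{1/(5k)})$ rational periodic points. Exchanging $A$ and $B$ exchanges the roles of periodic points and tail points.
\end{example}

\begin{remark}
We do not know whether $s^2$ can be replaced by $s\log s$ in Theorem \ref{main}. By the construction above, a bound $O(s^\theta)$ would imply that the pairwise sums of any $n$ distinct positive integers have $\gg n^{1/\theta}$ prime factors in total. Also, an improvement would have to use a feature of characteristic zero. Over $\mathbb F_q(t)$, the polynomial $(z^q-z)/(t^q-t)$ has degree $q$ and good reduction outside the $q+1$ places of degree one, and the $q^2$ points $a+bt$ with $a,b\in\mathbb F_q$ are all preperiodic.
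\end{remark}

\end{document}
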